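\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{fact}{Fact}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\B{{\mathfrak B}}
\def\Sym{{\mathfrak S}}

\begin{document}
\title{Virtual retracts of the fundamental groups\\ of the complement of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
\noindent
We determine, in the absence of essential tori, which fundamental groups of smooth
quasi-projective varieties are, up to finite index, retracts of fundamental groups of
complements of plane curves. The curves are obtained from discriminants by making
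finitely many loops central (Theorems 1 and 2). {\it Such a retraction exists whenever
the second rational homology of the group is cancelled by finitely many virtual
endomorphisms} (Theorem 3). {\it Modulo the classes of tori, this condition is also
necessary} (Theorem 4). It holds for mapping class groups of large genus and for Deligne's
group which is not residually finite. It fails for a cocompact lattice in
$\mathrm{PU}(3,2)$ (Theorem 5).
\end{abstract}

\section{Introduction}

A group is called {\it quasi-projective} if it is the fundamental group of a smooth
connected complex quasi-projective variety. It is called a {\it plane curve group} if the
variety can be taken to be the complement of a curve in $\PP^2$. This includes complements
of curves in $\C^2$. Free groups and braid groups are the classical examples, and the
method of Zariski and van Kampen presents any plane curve group by meridians.

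It is an old problem to find the properties which single out plane curve groups
(\cite[\S2.2]{Lb}). There are obstructions coming from homology and Alexander type
invariants (see \cite{LM}), but they concern the group itself, and say little about its
subgroups of finite index. For instance, Toledo \cite{T} found projective varieties whose
fundamental groups are not residually finite, whereas the same question for plane curves,
due to Zariski \cite[Ch.~VIII]{Z}, is recorded as open in \cite{KS} and \cite{Su}.

We study the following precise form of the problem. Call $G$ a {\it virtual retract} of
$\Gamma$ if there are a subgroup $\Gamma'$ of finite index in $\Gamma$ and homomorphisms
$G\to\Gamma'\to G$ whose composition is the identity. We ask {\it which quasi-projective
groups are virtual retracts of plane curve groups}. A surjection $\Gamma'\to G$ always
exists, since a surface is a branched cover of the plane. The difficulty is to split it.
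We show that the answer depends on the second homology, through the following notion.

\begin{defn}\label{bal}
A group $G$ is {\it balanced} if there are a subgroup $G_0$ of finite index and
homomorphisms $\varphi_1,\dots,\varphi_m:G_0\to G$, where $\varphi_1$ is the inclusion,
such that
\[
\varphi_{1*}+\dots+\varphi_{m*}\ =\ 0\ :\ H_2(G_0,\Q)\longrightarrow H_2(G,\Q).
\]
\end{defn}

The paper proceeds as follows. In \S2 we fibre an affine surface with fundamental group
$G$ by curves, and consider the discriminant of the monic functions on the fibres. The
motion of the zeros gives a homomorphism from the fundamental group of the complement of
the discriminant to a wreath product $G\wr\Sym_d$. Two lemmas on this fundamental group are
proved in \S3. Discriminants of linear systems on a single curve were studied by Dolgachev
and Libgober \cite{DL}. The closest earlier work is that on generic projections of
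surfaces by Auroux, Donaldson, Katzarkov and Yotov \cite{ADKY} and by Liedtke \cite{Ld},
who found the group $K_\ell$ of \S6 as a quotient of the fundamental group of a Galois
closure. These works describe quotients of the groups concerned, while we construct maps
in the opposite direction.

In \S4 we show that {\it the boundary of a small holomorphic disc can be made central
without leaving the class of plane curve groups} (Theorem 1). The construction is an
affine modification in the sense of \cite{KZ}. Birational transformations were used
earlier to produce central extensions of plane curve groups (see \cite{U}). In \S5 we
multiply $m$ monic functions together. This gives $m$ commuting homomorphisms into one
plane curve group, and we prove that {\it they coincide on the kernel of the monodromy}
(Theorem 2). Their use resembles Mather's displacement argument \cite{Mt}.

In \S6 we deduce the main lifting theorem (Theorem 3). It implies that {\it every
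balanced quasi-projective group has a subgroup of finite index which is a virtual retract
of the group of an irreducible affine plane curve}. Applied to Deligne's central extension
of $\mathrm{Sp}_{2g}(\Z)$ \cite{De}, the theorem answers Zariski's question in the negative.
It also shows that plane curve groups need not be good in the sense of Serre.

In \S7 we prove the converse modulo the classes of tori (Theorem 4). Thus {\it for groups
in which tori are rationally null-homologous, and in particular for hyperbolic groups,
being balanced is necessary and sufficient}. For the other groups a gap remains between
the two conditions, and we make no claim to characterize the plane curve groups themselves.
Finally, in \S8 we give {\it a projective variety such that no subgroup of finite index
of its fundamental group is a virtual retract of a plane curve group} (Theorem 5).

\section{Monic functions and their discriminant}

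Let $G$ be a quasi-projective group. We may write $G=\pi_1(X,*)$ for a smooth connected
{\it affine surface} $X$. Indeed, a smooth quasi-projective variety is homotopy equivalent
to a smooth affine one \cite{J}, whose dimension we may suppose to be at least $2$. In
dimension at least $3$, a general hyperplane section has the same fundamental group
(\cite[Part II, \S1.2]{GM}).

Two general linear forms give a finite morphism $(t,y):X\to\C^2$ such that $t$ has only
finitely many critical points. This morphism is flat. Hence $\OO(X)$ is a projective
$\C[t,y]$-module, and it is free by \cite{Se}. Fix a basis $e_1,\dots,e_k$, and an
integer $c\ge0$ bounding the degrees in $y$ of the coefficients of all products
$e_\alpha e_\beta$ in this basis.

For $\tau\in\C$, let $X_\tau$ be the curve $\{t=\tau\}$. For $n\ge c+3$, put
\[
V_n:=\bigoplus_{\alpha=1}^{k}\ \bigoplus_{0\le j<n-c}\C\, y^je_\alpha\ \subset\ \OO(X_\tau),
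\qquad
A_n:=\{(\tau,f)\mid \tau\in\C,\ f\in y^n+V_n\}.
\]
Then $A_n$ is an affine space. We denote its fibre over $\tau$ by $A_{n,\tau}$, and the
zero scheme of $f$ in $X_\tau$ by $Z(f)$.

\begin{fact}\label{f1}
{\rm i)} The schemes $Z(f)$ form a finite flat family of degree $d:=kn$ over $A_n$.

{\rm ii)} Multiplication of functions defines a morphism $A_n\times_\C A_{n'}\to A_{n+n'}$.

{\rm iii)} The restriction $V_n\to\OO(Z)$ is surjective if $Z\subset X_\tau$ has length at
most $n-c$, and also if $Z=Z(f)$ with $f\in A_{n',\tau}$ and $n'\le n-c$.
\end{fact}
\begin{proof}
The matrix of multiplication by $f$ is $y^nI$ plus a matrix of degree less than $n$ in
$y$. By division with remainder, the $y^je_\alpha$ with $j<n$ form a basis of $\OO(Z(f))$,
and likewise over the coordinate ring of $A_n$. This proves i) and the second case of
iii). In the first case, $y$ satisfies on $Z$ a monic equation of degree $n-c$. Assertion
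ii) follows by counting degrees in $y$.
\end{proof}

Let $U_n\subset A_n$ be the set where $Z(f)$ is reduced. It is the non-vanishing set of a
polynomial, the discriminant of the family. A point $(\tau,f)$ lies in $U_n$ if and only
if $f$ vanishes at no critical point of $t$ and has only simple zeros on $X_\tau$. For
$x\in X$, put
\[
U_n(x):=\{f\mid (t(x),f)\in U_n,\ f(x)=0\}.
\]

\begin{fact}\label{f2}
If $x$ is not a critical point of $t$, then $U_n(x)$ is a non-empty Zariski open subset of
an affine space. In particular, $U_n$ meets every $A_{n,\tau}$. The hypersurface
$A_n\setminus U_n$ is irreducible.
\end{fact}
\begin{proof}
We apply Fact \ref{f1} iii) to schemes of length at most $3$. In the affine space of all
$f\in A_{n,t(x)}$ with $f(x)=0$, a multiple zero at $x$ and a zero at a given critical
point are conditions of codimension one. A multiple zero at another non-critical point
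$x'$ is a condition of codimension two, and $x'$ moves on a curve. This proves the first
assertion.

The pairs $(x,f)$ such that $x$ is non-critical and is a multiple zero of $f$ form an
affine bundle over an open subset of $X$, so that their image in $A_n$ is irreducible.
The rest of the hypersurface $A_n\setminus U_n$ consists of functions vanishing at a
critical point. It has codimension two, and contains no component.
\end{proof}

Let $b=(\tau_0,f_0)\in U_n$, let $x_1,\dots,x_d$ be the zeros of $f_0$, and choose paths
in $X$ from $*$ to the $x_i$. Along a loop at $b$, the zeros trace $d$ paths in $X$. This
defines the {\it monodromy}
\begin{equation}\label{rho}
\rho\ :\ \pi_1(U_n,b)\longrightarrow G\wr\Sym_d=G^d\rtimes\Sym_d .
\end{equation}
Other choices replace its image by a conjugate subgroup.

\section{Zariski--van Kampen method in families}

We shall often use that adding a divisor to its complement in a smooth variety divides the
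fundamental group by the normal closure of one meridian for each irreducible component. We
also need the following result of Nori \cite[Lemma 1.5]{N}. Let $p:Y\to Y'$ be a dominant
morphism of smooth connected varieties. Then $p$ is a fibre bundle over a non-empty Zariski
open set. If its fibre $F$ there is connected, and if outside a set of codimension two every
fibre has a smooth point, then
\begin{equation}\label{nori}
\pi_1(F)\longrightarrow\pi_1(Y)\longrightarrow\pi_1(Y')\longrightarrow 1
\end{equation}
is exact.

From now on $b$ is a general point of $U_n$, and we put
\[
\pi:=\pi_1(U_n,b),\qquad N:=\ker\rho .
\]

\begin{lem}\label{fix}
Let $1\le i\le d$.

{\rm i)} For every $g\in G$ there is a loop at $b$ along which $x_i$ traces a closed path
of class $g$.

{\rm ii)} Every element of $N$ is represented by a loop in $U_n(x_i)$.
\end{lem}
\begin{proof}
The triples $(\tau,f,x)$ with $(\tau,f)\in U_n$ and $x\in Z(f)$ form a finite covering
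$U'$ of $U_n$. It is also an open subset of an affine bundle over $X$, and the fibre of
$U'\to X$ over $x$ is $U_n(x)$. By Fact \ref{f2}, the sequence \eqref{nori} applies to
$U'\to X$. As $b$ is general, all the $x_i$ lie in the open set over which this map is a
fibre bundle. Surjectivity gives i). An element of $N$ lifts to a loop at $(b,x_i)$ whose
image in $\pi_1(X)$ is trivial, so exactness gives ii).
\end{proof}

For $m\ge2$, let $P:=U_n\times_\C\dots\times_\C U_n$ be the $m$-fold fibre product over
the $\tau$-line. It is the complement of a hypersurface in an affine space.

\begin{lem}\label{prod}
The projections induce an isomorphism $\pi_1(P,(b,\dots,b))\simeq\pi^m$.
\end{lem}
\begin{proof}
Let $S\subset\C$ be a finite set outside which $U_n\to\C$ is a fibre bundle. We have
$\tau_0\notin S$. Let $\Phi$ be the fundamental group of the fibre over $\tau_0$. The
fibres over $S$ are non-empty, irreducible and reduced. Hence we can lift a geometric
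basis of the free group $\pi_1(\C\setminus S)$ to meridians $\lambda_s$ $(s\in S)$ of
these fibres. The part of $U_n$ over $\C\setminus S$ has fundamental group
$\Phi\rtimes\langle\lambda_s\rangle$. Therefore $\pi=\Phi/R$, where $R$ is the normal
closure of the elements $u^{-1}\lambda_s(u)$ for $u\in\Phi$ and $s\in S$.

The diagonal map sends the $\lambda_s$ to meridians of the fibres of $P$ over $S$, and
they act diagonally on $\Phi^m$. The same computation gives $\pi_1(P)=\Phi^m/R^m$.
\end{proof}

\section{Central loops}

Let $U=\{\Delta\ne0\}\subset\C^l$, where $l\ge2$ and $\Delta$ is an irreducible
polynomial. Let $\phi$ be a holomorphic map from a disc about $0\in\C$ to $\C^l$, with
$\Delta\circ\phi\not\equiv0$. An element of $\pi_1(U)$ which is freely homotopic to the
image under $\phi$ of a small circle about $0$ will be called a {\it disc loop}.

\begin{theorem}\label{central}
Let $z_1,\dots,z_r$ be disc loops. The quotient of $\pi_1(U)$ by the relations which make
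$z_1,\dots,z_r$ central is isomorphic to $\pi_1(\C^2\setminus C)$ for an irreducible curve
$C$.
\end{theorem}
\begin{proof}
Let $\phi$ define $z_1$. Let $e$ be the order of $\Delta\circ\phi$ at $0$, and let
$\phi_e$ be the Taylor polynomial of $\phi$ of order $e$. For $(s,w)\in\C\times\C^l$ we
have
\[
\Delta\bigl(\phi_e(s)+s^{e+1}w\bigr)=s^e\Delta_1(s,w),
\]
where $\Delta_1$ is a polynomial and $\Delta_1(0,w)$ is a non-zero constant. Put
$U_1:=\{\Delta_1\ne0\}$. The map $(s,w)\mapsto(s,\phi_e(s)+s^{e+1}w)$ identifies
$\{\Delta_1=0\}$ with $\C^\times\times\{\Delta=0\}$, which is irreducible. It also
identifies $U_1\setminus\{s=0\}$ with $\C^\times\times U$.

The disc $s\mapsto\bigl(s,(\phi(s)-\phi_e(s))/s^{e+1}\bigr)$ is transversal to
$\{s=0\}$, and its boundary has the class $(1,z_1)\in\Z\times\pi_1(U)$ up to conjugation.
Therefore
\[
\pi_1(U_1)\ \simeq\ (\Z\times\pi_1(U))/\langle\!\langle(1,z_1)\rangle\!\rangle
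\ \simeq\ \pi_1(U)/\langle\!\langle\,[z_1,\pi_1(U)]\,\rangle\!\rangle .
\]
The quotient map is induced by the inclusion of $U$ as the slice $\{s=1\}$. Hence the
images of $z_2,\dots,z_r$ are disc loops in $U_1$, and we can repeat the construction.
After $r$ steps, we cut by a general affine plane. This preserves the fundamental group by
the Zariski--Lefschetz theorem \cite{HL}, and irreducibility by Bertini's theorem.
\end{proof}

\section{Products of monic functions}

We number $md$ letters by the pairs $(i,a)$ with $1\le i\le d$ and $1\le a\le m$. The
letters with a given $a$ form the $a$-th {\it block}.

\begin{theorem}\label{blocks}
For every $m\ge2$, the monodromy of $U_{mn}$ factors through a homomorphism
$\rho_m:\Gamma\to G\wr\Sym_{md}$, where $\Gamma$ is a quotient of $\pi_1(U_{mn})$
isomorphic to the group of an irreducible affine plane curve, and there are homomorphisms
$j_1,\dots,j_m:\pi\to\Gamma$ with the following properties.

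{\rm i)} The images of $j_a$ and $j_{a'}$ commute elementwise for $a\ne a'$.

{\rm ii)} The element $\rho_mj_a(\gamma)$ is $\rho(\gamma)$ on the $a$-th block, and is
trivial on the other blocks.

{\rm iii)} We have $j_1=\dots=j_m$ on $N$.

{\rm iv)} The image of $\rho_m$ contains the transposition of $(i,1)$ and $(i,a)$ in
$\Sym_{md}$, for all $i$ and all $a\ne1$.
\end{theorem}

\begin{proof}
{\it Step 1. The group $\Gamma$.}
Let $P^\circ\subset P$ be the open set where no two of the functions have a common zero.
It is the inverse image of $U_{mn}$ under the multiplication map
$\mu(\tau,f_1,\dots,f_m)=(\tau,f_1\cdots f_m)$. Let $h_1,\dots,h_r$ be irreducible
polynomials defining the components of $P\setminus P^\circ$, and let $z_1,\dots,z_r$ be
meridians of these components.

The $\mu_*z_\nu$ are disc loops. They have trivial monodromy, since they bound discs in
$P$, and over such a disc the zeros of each factor form a trivial covering. Let $\Gamma$ be
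the quotient of $\pi_1(U_{mn})$ which makes them central, and let $Z\subset\Gamma$ be the
central subgroup which they generate. By Fact \ref{f2} and Theorem \ref{central}, $\Gamma$
is the group of an irreducible affine curve. The monodromy descends to a homomorphism
$\rho_m$ which is trivial on $Z$.

We fix base points as follows. Choose disjoint discs $D_i\subset X_{\tau_0}$ about the
$x_i$, and a ball $\B\subset U_n\cap A_{n,\tau_0}$ about $f_0$ whose members have exactly
one zero in each $D_i$. Take the base point $(f_1,\dots,f_m)$ in the connected set
$\B^m\cap P^\circ$. The letter $(i,a)$ is the zero of $f_a$ in $D_i$, and it is joined to
$x_i$ inside $D_i$. Since $\B^m$ is contractible, Lemma \ref{prod} identifies the
fundamental group of $P$ at this point with $\pi^m$.

\smallskip
{\it Step 2. The homomorphisms.}
The inclusion into $P$ and the winding numbers of the $h_\nu$ give a homomorphism
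\begin{equation}\label{split}
\pi_1(P^\circ)/\langle\!\langle\,[z_\nu,\pi_1(P^\circ)]\,\rangle\!\rangle
\ \longrightarrow\ \pi^m\times\Z^r .
\end{equation}
The first component is surjective. Its kernel is generated by the central elements $z_\nu$,
which the second component maps to a basis of $\Z^r$. Hence \eqref{split} is an
isomorphism. Let $j'_a:\pi\to\Gamma$ be the restriction of $\mu_*$ to the $a$-th factor.
The $j'_a$ satisfy i) and ii). Moreover,
\begin{equation}\label{mod}
\mu_*\alpha\ \equiv\ j'_1(\gamma_1)\cdots j'_m(\gamma_m)\pmod Z
\end{equation}
for every loop $\alpha$ in $P^\circ$ whose class in $P$ is $(\gamma_1,\dots,\gamma_m)$.

We shall find, for each $a\ne1$, an element $s\in\Gamma$ such that
\begin{equation}\label{swap}
s\,j'_1(\gamma)\,s^{-1}\equiv j'_a(\gamma)\!\!\pmod Z\quad(\gamma\in\pi),
\qquad
s\,j'_1(\gamma)\,s^{-1}=j'_1(\gamma)\quad(\gamma\in N).
\end{equation}
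Then $j_1:=j'_1$ and $j_a:=s\,j'_1\,s^{-1}$ satisfy i), ii) and iii).

All of the above is compatible with moving the base point along a path in
$\B^m\cap P^\circ$. We may therefore choose the base point separately for each $a$. To
simplify the notation, let $a=2$.

\smallskip
{\it Step 3. The exchange of two factors.}
Choose $f_3,\dots,f_m\in\B$ such that no two of $f_0,f_3,\dots,f_m$ have a common zero, and
put $q:=f_3\cdots f_m$. The function $f_0^2q$ has double zeros at $x_1,\dots,x_d$, and its
other zeros are simple. In a coordinate $v$ centred at $x_i$, a nearby function is a unit
times $v^2+p_1v+p_0$. Put $\delta_i:=p_1^2-4p_0$. The differential of $\delta_i$ at
$f_0^2q$ is a non-zero multiple of the evaluation at $x_i$. By Fact \ref{f1} iii), these
$d$ evaluations are linearly independent on $V_{mn}$. Hence there is a polydisc
$\Omega\subset A_{mn,\tau_0}$ about $f_0^2q$ on which $\delta_1,\dots,\delta_d$ are part of
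the coordinates, and
\[
\Omega\cap U_{mn}=\{\delta_1\cdots\delta_d\ne0\}.
\]
Its fundamental group is the free abelian group on the meridians $s_1,\dots,s_d$. Along
$s_i$ the two zeros near $x_i$ are exchanged, the others return to their places, and no
zero leaves its disc. This proves iv).

Let $\B_0\subset\B$ be a ball about $f_0$, so small that its members have no common zero
with $q$, and that $ff'q\in\Omega$ for all $f,f'\in\B_0$. The set
\[
W:=\bigl(\B_0\times\B_0\times\{(f_3,\dots,f_m)\}\bigr)\cap P^\circ
\]
is connected, and $\mu(W)\subset\Omega\cap U_{mn}$. We take the base point in $W$. Let
$\epsilon$ be the involution of $P^\circ$ which exchanges the first two functions, and let
$\beta$ be a path in $W$ from the base point to its image under $\epsilon$. Since
$\mu\epsilon=\mu$, the path $s:=\mu\beta$ is a loop. It lies in $\Omega$, so that {\it $s$
is a product of powers of $s_1,\dots,s_d$}.

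If a loop $\alpha$ in $P^\circ$ has the class $(\gamma,1,\dots,1)$ in $P$, then
$\beta\cdot\epsilon\alpha\cdot\beta^{-1}$ has the class $(1,\gamma,1,\dots,1)$. By
\eqref{mod}, this proves the first half of \eqref{swap}.

\smallskip
{\it Step 4. Commutation with $N$.}
It remains to show that $j'_1(\gamma)$ commutes with $s_i$ for all $\gamma\in N$ and all
$i$. By Fact \ref{f1} iii), there is $f'\in\B_0$ whose only common zero with $f_0$ is
$x_i$. By Lemma \ref{fix} ii), $\gamma$ is represented by a loop $f(u)$, $0\le u\le1$, in
$U_n(x_i)$. To vanish at a zero of $f'q$ other than $x_i$ is a proper complex analytic
condition on $U_n(x_i)$, which $f_0$ does not satisfy. After a small homotopy, we may
therefore assume that $x_i$ is the only common zero of $f(u)$ and $f'q$, for all $u$.

Let $\Sigma\subset A_{mn,\tau_0}$ be the set of functions which vanish at no critical
point, have exactly one double zero, and have only simple zeros otherwise. The loop
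$f(u)f'q$ lies in $\Sigma$. By the computation of Step 3, $\Sigma$ is an open subset of the
smooth locus of the hypersurface $A_{mn,\tau_0}\setminus U_{mn}$. A punctured tubular
neighbourhood $\Sigma^*$ of $\Sigma$ is contained in $U_{mn}$, and has the homotopy type of
an oriented circle bundle over $\Sigma$. Hence the meridian commutes with every loop in
$\Sigma^*$.

Choose $f''\in\B_0$ very close to $f'$, with $f''(x_i)\ne0$. By compactness,
\[
\alpha(u):=(f(u),f'',f_3,\dots,f_m)
\]
is a loop in $P^\circ$, and $\mu\alpha$ lies in $\Sigma^*$. The initial point of $\alpha$
lies in $W$, and we join it to the base point inside $W$. The point $f_0f'q\in\Omega$ lies
on the branch $\{\delta_i=0\}$, so that the meridian of $\Sigma$ there is $s_i$. Thus
$\mu_*\alpha$ commutes with $s_i$. By \eqref{mod}, it differs from $j'_1(\gamma)$ by a
central element. This proves \eqref{swap}, and Theorem \ref{blocks} follows.
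\end{proof}

\section{Lifting of homomorphisms}

We first choose the degree $n$.

\begin{fact}\label{iota}
For a suitable $n$ and a suitable numbering of the zeros, there is a homomorphism
$\iota:G\to G^d\cap\rho(\pi)$ whose first coordinate is the identity of $G$.
\end{fact}
\begin{proof}
For $\ell\ge3$, put
$K_\ell:=\{(g_1,\dots,g_\ell)\in G^\ell\mid g_1\cdots g_\ell\in[G,G]\}$. We apply Theorem
\ref{blocks} with $m=\ell$. Given $g\in G$, let $\gamma\in\pi$ be as in Lemma \ref{fix} i)
for $i=1$. The commutator of $\rho_\ell j_1(\gamma)$ with the transposition of $(1,1)$ and
$(1,a)$ has the entries $g$ and $g^{-1}$ at these two letters, and $1$ elsewhere. Such
elements generate a copy of $K_\ell$ on the letters $(1,1),\dots,(1,\ell)$, because the
commutator of $(g,g^{-1},1)$ and $(h,1,h^{-1})$ is $([g,h],1,1)$. This copy is normalized
by $G^{\ell d}$. Hence, after replacing $n$ by $\ell n$, the image of \eqref{rho} contains
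$K_\ell$ on some $\ell$ letters, for any choice of the base point and of the paths.

It remains to map $G$ to some $K_\ell$. Let $e\ge1$ annihilate the torsion of
$H_1(G,\Z)$, and let $g_1,\dots,g_p\in G$ represent a basis of the free abelian group
$eH_1(G,\Z)$. Write $e[g]=\sum_\nu\chi_\nu(g)[g_\nu]$. Then
\[
\iota(g):=\bigl(\underbrace{g,\dots,g}_{e},\
g_1^{-\chi_1(g)},\dots,g_p^{-\chi_p(g)},\ 1,1\bigr)
\]
defines a homomorphism from $G$ to $K_{e+p+2}$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{lift}
Let $G$ be a quasi-projective group, let $H$ be a finitely presented group, and let
$\varphi_1,\dots,\varphi_m:H\to G$ be homomorphisms such that $\sum_a\varphi_{a*}$
vanishes on $H_2(H,\Q)$. Then there are an irreducible curve $C\subset\C^2$, a subgroup
$\Gamma'$ of finite index in $\pi_1(\C^2\setminus C)$, and homomorphisms
\[
H\ \stackrel{\theta}{\longrightarrow}\ \Gamma'\ \stackrel{r}{\longrightarrow}\ G
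\qquad\text{with}\qquad r\circ\theta=\varphi_1 .
\]
\end{theorem}
\begin{proof}
The image of $\sum_a\varphi_{a*}$ on $H_2(H,\Z)$ is a finitely generated torsion group.
Let $e'\ge1$ annihilate it, and let $e''\ge2$ annihilate the torsion of $H_1(H,\Z)$. For
any abelian group $A$ and any $\kappa\in H^2(G,A)$, the class $e'\sum_a\varphi_a^*\kappa$
vanishes on $H_2(H,\Z)$. It therefore lies in $\mathrm{Ext}(H_1(H,\Z),A)$, which is
annihilated by $e''$. After repeating the list of the $\varphi_a$ $e'e''$ times, we may
assume that $m\ge2$ and that
\begin{equation}\label{zero}
\textstyle\sum_a\varphi_a^*=0\ :\ H^2(G,A)\longrightarrow H^2(H,A)
\qquad\text{for every abelian group $A$.}
\end{equation}

Take $n$ and $\iota$ from Fact \ref{iota}, and then $\Gamma$ and $j_1,\dots,j_m$ from
Theorem \ref{blocks}. Put $A:=j_1(N)$. By i) and iii) of that theorem, $A$ commutes
elementwise with the image of every $j_a$. In particular, $A$ is abelian. By ii),
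$\rho_m(A)=1$.

Choose a map of sets $\sigma:G\to\pi$ with $\rho\sigma=\iota$. The element
$\sigma(g)\sigma(g')\sigma(gg')^{-1}$ lies in $N$, so that its image $\kappa(g,g')\in A$
under $j_a$ does not depend on $a$. Thus $\kappa$ is a $2$-cocycle of $G$ with values in
the trivial module $A$. For $h\in H$, put
\[
\theta_0(h):=\prod_{a=1}^m j_a\bigl(\sigma(\varphi_a h)\bigr).
\]
Since factors with different $a$ commute, we have
\[
\theta_0(h)\,\theta_0(h')=
\Bigl(\prod_{a=1}^m\kappa(\varphi_ah,\varphi_ah')\Bigr)\,\theta_0(hh').
\]
By \eqref{zero}, the cocycle in parentheses is of the form
$\eta(h)\eta(h')\eta(hh')^{-1}$ for a map $\eta:H\to A$. Hence
$\theta:=\eta^{-1}\theta_0$ is a homomorphism $H\to\Gamma$, and
\[
\rho_m\theta(h)=(\iota\varphi_1h,\dots,\iota\varphi_mh)\in G^{md}.
\]
Let $\Gamma'$ be the stabilizer of the letter $(1,1)$, and let $r:\Gamma'\to G$ be the
entry of $\rho_m$ at this letter. Then $\theta(H)\subset\Gamma'$ and $r\theta=\varphi_1$.
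\end{proof}

\begin{cor}\label{suff}
Let $G$ be a quasi-projective group. Each of the following statements holds for the group
$\Gamma$ of a suitable irreducible affine plane curve.

{\rm i)} Some central extension of $G$ is a subgroup of $\Gamma$.

{\rm ii)} If an endomorphism of $G$ acts as $-1$ on $H_2(G,\Q)$, for instance if
$H_2(G,\Q)=0$, then $G$ is a virtual retract of $\Gamma$.

{\rm iii)} If $G$ is balanced, then a subgroup of finite index of $G$ is a virtual retract
of $\Gamma$.
\end{cor}
\begin{proof}
i) In the preceding proof, $\rho_m$ maps $j_1(\rho^{-1}(\iota G))$ onto a copy of $G$,
with the central kernel $A$. This does not use the $\varphi_a$.
ii) Apply Theorem \ref{lift} to the identity and the given endomorphism.
iii) Apply it to $H=G_0$. Then $r^{-1}(G_0)$ has finite index and retracts onto
$\theta(G_0)$.
\end{proof}

Let $\mathrm{Mod}_g$ be the mapping class group of a closed surface of genus $g$, and let
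$\widetilde{\mathrm{Sp}}_{2g}(\Z)$ be the inverse image of $\mathrm{Sp}_{2g}(\Z)$ in the
universal cover of $\mathrm{Sp}_{2g}(\R)$.

\begin{cor}\label{ex}
For all large $g$, each of the groups $\mathrm{Mod}_g$, $\mathrm{Sp}_{2g}(\Z)$ and
$\widetilde{\mathrm{Sp}}_{2g}(\Z)$ is a virtual retract of the group of an irreducible
affine plane curve. Consequently, a plane curve group need not be residually finite, and
need not be good in the sense of Serre.
\end{cor}
\begin{proof}
These are the orbifold fundamental groups of $\mathcal M_g$, of $\mathcal A_g$, and of the
$\C^\times$-bundle of the Hodge line bundle on $\mathcal A_g$. Each of these orbifolds is
the quotient of a smooth quasi-projective variety by a finite group. If we multiply the
variety by a simply connected smooth quasi-projective variety on which the finite group
acts freely, the quotient becomes a smooth variety with the same fundamental group. Thus the
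three groups are quasi-projective.

For large $g$, the first two groups are perfect, and their second rational cohomology is
the line spanned by the Hodge class (\cite{Ha}, \cite{B}). Complex conjugation induces an
automorphism which changes the sign of this class. The Gysin sequence shows that the third
group has no second rational cohomology. Hence Corollary \ref{suff} ii) applies to all three.

By Deligne \cite{De}, every subgroup of finite index of $\widetilde{\mathrm{Sp}}_{2g}(\Z)$
contains the subgroup $2\Z$ of the central kernel $\Z$. So no group containing
$\widetilde{\mathrm{Sp}}_{2g}(\Z)$ is residually finite. Deligne's theorem also shows that
the reduction modulo $3$ of the extension class is non-zero on every subgroup of finite
index of $\mathrm{Sp}_{2g}(\Z)$. The same is then true of its pull-back under a retraction
$\Gamma'\to\mathrm{Sp}_{2g}(\Z)$. This pull-back does not come from the profinite completion
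of $\Gamma'$. So $\Gamma'$ is not good, and neither is $\Gamma$, since goodness passes to
subgroups of finite index.
\end{proof}

\section{Classes of tori and the converse}

For a group $G$, let $T(G)\subset H_2(G,\Q)$ be the span of the images of $H_2(\Z^2,\Q)$
under all homomorphisms $\Z^2\to G$. The following fact is classical.

\begin{fact}\label{tori}
If $\Gamma$ is a plane curve group, then $T(\Gamma)=H_2(\Gamma,\Q)$.
\end{fact}
\begin{proof}
Let $U=\PP^2\setminus C$, and let $S$ be the singular set of $C$. The Gysin sequence
contains
\[
H_1(C\setminus S)\longrightarrow H_2(U)\longrightarrow H_2(\PP^2\setminus S)=H_2(\PP^2).
\]
The second map is zero, since a cycle in $U$ does not meet $C$. The first map sends a loop
to the tube over it, which is a torus. Finally, $H_2(U)\to H_2(\pi_1(U))$ is surjective.
\end{proof}

\begin{theorem}\label{conv}
Let $G$ be a virtual retract of a plane curve group. Then there are a subgroup $G_0$ of
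finite index and homomorphisms $\varphi_1,\dots,\varphi_m:G_0\to G$, where $\varphi_1$ is
the inclusion, such that $\sum_a\varphi_{a*}$ maps $H_2(G_0,\Q)$ into $T(G)$.
\end{theorem}
\begin{proof}
Let $G\subset\Gamma'\subset\Gamma$, and let $r:\Gamma'\to G$ be the retraction. Let
$\Gamma''\subset\Gamma'$ be a normal subgroup of finite index of $\Gamma$, with coset
representatives $\gamma_1=1,\gamma_2,\dots,\gamma_m$. Put $G_0:=G\cap\Gamma''$ and
$\varphi_a(g):=r(\gamma_ag\gamma_a^{-1})$.

On $H_2(\Gamma'',\Q)$, the sum of the conjugations by the $\gamma_a$ is equal to the
natural map to $H_2(\Gamma,\Q)$ followed by the transfer. The transfer of the class of a
torus is represented by a finite covering of that torus, which is a union of tori. By Fact
\ref{tori}, the sum has its image in $T(\Gamma'')$. We conclude by applying $r_*$.
\end{proof}

\begin{cor}\label{crit}
Let $G$ be a quasi-projective group with $T(G)=0$. Then some subgroup of finite index of
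$G$ is a virtual retract of a plane curve group if and only if $G$ is balanced.
\end{cor}
\begin{proof}
One direction is Corollary \ref{suff} iii). For the other, apply Theorem \ref{conv} to the
subgroup, and compose the $\varphi_a$ with its inclusion into $G$.
\end{proof}

The condition $T(G)=0$ holds for every hyperbolic group, because its abelian subgroups are
virtually cyclic. We do not know the answers to the following questions.

\begin{question}
Is the conclusion of Theorem \ref{conv} sufficient, up to finite index, for
quasi-projective groups with $T(G)\ne0$?
\end{question}

\begin{question}
Is there a cocompact lattice in $\mathrm{PU}(2,1)$ which is not balanced?
\end{question}

\section{A lattice in $\mathrm{PU}(3,2)$}

We show that the homological hypothesis in Corollary \ref{suff} iii) cannot be omitted.

Let $K=\Q(\sqrt{-1})$. Let $D$ be the central division algebra of degree $5$ over $K$ with
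the invariants $1/5$ and $-1/5$ at the two primes above $5$, and $0$ elsewhere. Its
corestriction to $\Q$ is split, so that $D$ has an involution $*$ which is non-trivial on
$K$ (\cite[Theorem 3.1]{KMRT}). The hermitian elements of $D$ are dense among those of
$D\otimes\R\simeq M_5(\C)$. After twisting $*$ by one of them, we may assume that it has
signature $(3,2)$.

The $K$-linear automorphisms of $(D,*)$ form an adjoint algebraic group $\mathbf G$ over
$\Q$, with $\mathbf G(\R)=\mathrm{PU}(3,2)$. It is anisotropic, because $D$ is a division
algebra. Let $G\subset\mathbf G(\Q)$ be a torsion-free arithmetic subgroup. The quotient
$M$ of the associated bounded symmetric domain by $G$ is a smooth projective variety of
dimension $6$. It is aspherical, with $\pi_1(M)=G$.

\begin{theorem}\label{lattice}
No subgroup of finite index of $G$ is a virtual retract of a plane curve group.
\end{theorem}
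\begin{proof}
A subgroup of finite index is again a torsion-free arithmetic subgroup, so it suffices to
treat $G$. Let $\omega\in H^2(G,\R)$ be the K\"ahler class. It is a bounded class
\cite{DT}. As $\Z^2$ is amenable, $\omega$ vanishes on $T(G)$.

Let $G_0\subset G$ have finite index, and let $\varphi:G_0\to G$ be a non-trivial
homomorphism. We claim that $\varphi^*\omega=\omega|_{G_0}$. The image of $\varphi$ is
infinite, and $\mathrm{PU}(3,2)$ is simple of real rank $2$. Hence $\varphi$ is injective
by the normal subgroup theorem \cite[Ch.~IV]{Ma}. The covering of $M$ defined by
$\varphi(G_0)$ then has non-zero homology in degree $12$. So it is compact, and
$\varphi(G_0)$ is a cocompact lattice.

By Mostow rigidity \cite{Mo}, $\varphi$ extends to an automorphism of $\mathbf G$ over
$\R$. It maps the Zariski dense subgroup $G_0$ of $\mathbf G(\Q)$ into $\mathbf G(\Q)$, so
it is defined over $\Q$. By \cite[Theorem 26.9]{KMRT}, it is induced by an automorphism
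$\alpha$ of the $\Q$-algebra with involution $(D,*)$. If $\alpha$ were non-trivial on $K$,
then $x\mapsto\alpha(x^*)$ would be a $K$-linear anti-automorphism of $D$. This is
impossible, since $D$ has order $5$ in the Brauer group of $K$. Therefore
$\alpha\in\mathbf G(\Q)$, and $\varphi$ is the conjugation by a holomorphic isometry. This
proves the claim.

Suppose that $G$ is a virtual retract of a plane curve group, and take
$\varphi_1,\dots,\varphi_m$ from Theorem \ref{conv}. Then $\sum_a\varphi_a^*\omega=0$. By
the claim, this sum is a positive multiple of $\omega|_{G_0}$. But the K\"ahler class of a
compact manifold of positive dimension is not zero, a contradiction.
\end{proof}

\end{document}
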